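\documentclass[11pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{denot}[thm]{Notations}
\newtheorem{hypot}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Pr}{\mathrm{P}}
\newcommand{\Ex}{\mathrm{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\pc}{p_{\mathrm c}}
\newcommand{\pu}{p_{\mathrm u}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}
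\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}

\title{Non-uniqueness phase of Bernoulli site and bond percolation\\
on all non-amenable quasi-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Bernoulli percolation on non-amenable quasi-transitive graphs, a class
which includes the Cayley graphs of the reflection groups of all finite-volume
hyperbolic Coxeter polyhedra. For both site and bond percolation we show that:
\begin{itemize}
\item $\pc<\pu$ on every such graph, as conjectured by Benjamini and Schramm;
\item $\pu-\pc$ has a positive lower bound which depends only on the degree, the
isoperimetric constant and the number of vertex orbits.
\end{itemize}
For bond percolation the first statement was recently proved by OpenAI. To our
knowledge its site version, which contains the bond version, is new, and the
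second statement is new for both models. Both follow from a uniform $\ell^2$
bound for the two-point function slightly above $\pc$. The proof treats
unimodular and non-unimodular graphs alike.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be an infinite, connected, locally finite simple graph with vertex
set $V$, and let $p\in[0,1]$. In \emph{Bernoulli site percolation} the vertices
are declared open independently, each with probability $p$. In \emph{Bernoulli
bond percolation} the same is done with the edges. The components of the open
subgraph are called \emph{clusters}.

\begin{df}
In either model we put
\begin{align*}
\pc(\Gamma)&=\inf\{p:\text{an infinite cluster exists with positive probability}\},\\
\pu(\Gamma)&=\inf\{p:\text{a.s.\ there is exactly one infinite cluster}\}.
\end{align*}
\end{df}

\begin{df}
For $K\subseteq V$ let $\partial K$ be the set of vertices outside $K$ which have
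a neighbour in $K$. Let $h(\Gamma)=\inf|\partial K|/|K|$, where $K$ ranges over
non-empty finite sets. We write $\GG(d,h,\nu)$ for the class of graphs with all
degrees at most $d$, with $h(\Gamma)\ge h$, and with at most $\nu$ orbits of
$\mathrm{Aut}(\Gamma)$ on $V$. A graph is \emph{quasi-transitive} if it has
finitely many such orbits, and it is then called \emph{non-amenable} if
$h(\Gamma)>0$.
\end{df}

On a quasi-transitive graph the number of infinite clusters is a.s.\ constant and
belongs to $\{0,1,\infty\}$ \cite{NS}. In the amenable case it is never infinite
\cite{BK,GKN}, so $\pc=\pu$. The converse was proposed in 1996, in a paper whose
standing model is site percolation.

\begin{conj}[{\cite[Conjecture 6]{BS96}}]\label{conj}
Every non-amenable quasi-transitive graph has $\pc<\pu$.
\end{conj}

Early results concern products of a tree of large degree with $\ZZ^n$ \cite{GN},
planar graphs \cite{Lal,BS01} and suitably chosen Cayley graphs of any
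non-amenable group \cite{PSN}. Czajkowski \cite{Cz} proved the inequality, in both
models, for the standard Cayley graphs of reflection groups of Coxeter polyhedra
in $\mathbb{H}^3$ which have at least $13$ faces or are compact and right-angled.

The later general theorems are stated for bond percolation. Hutchcroft settled
graphs with a non-unimodular quasi-transitive group of automorphisms \cite{Hu20}
and Gromov hyperbolic graphs \cite{Hu19}. In \cite{Hu19} he also put forward the
stronger conjecture that the two-point function is a bounded operator on
$\ell^2(V)$ for some $p>\pc$. Choi and Seo \cite{CS} treated acylindrically
hyperbolic groups. In September 2026 OpenAI \cite{OAI} proved both conjectures for
bond percolation on all non-amenable quasi-transitive graphs, with constants which
may depend on the graph.

Bond percolation is site percolation on the line graph, but we know of no
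reduction in the other direction. Here we prove conjecture \ref{conj} for both
models, with a uniform gap. Let $T_p(x,y)$ be the probability that $x$ and $y$ lie
in the same cluster, and let $\|T_p\|$ be the norm of this matrix on $\ell^2(V)$.
Our two main theorems are the following.

\begin{thm}\label{main}
For all $d,\nu$ and $h>0$ there is $\eps=\eps(d,h,\nu)>0$ such that
$$\pu(\Gamma)\ge\pc(\Gamma)+\eps$$
for site and for bond percolation on every $\Gamma\in\GG(d,h,\nu)$. In particular,
conjecture \ref{conj} holds for both models.
\end{thm}

\begin{thm}\label{norm}
For all $d,\nu$ and $h>0$ there are $\eps>0$ and $C<\infty$ such that, for site
and for bond percolation on every $\Gamma\in\GG(d,h,\nu)$, we have $\pc+\eps<1$,
$$\|T_{\pc+\eps}\|\le C,\qquad\text{and}\qquad
\sum_yT_p(x,y)\le\frac{C}{\pc-p}\quad\text{for }p<\pc,\ x\in V.$$
\end{thm}

\begin{rem}
Theorem \ref{norm} gives the triangle condition $T_{\pc}^3(x,x)\le C^3$, with a
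uniform constant. Neither $d$ nor $\nu$ can be omitted from theorem \ref{main}
(see section \ref{secrems}).
\end{rem}

For reflection groups this removes the restrictions of \cite{Cz} on the dimension,
the angles and the number of faces.

\begin{cor}\label{coxeter}
Let $(G,S)$ be an infinite Coxeter system with $|S|=k$, for instance one given by
a Coxeter $k$-hedron in $\mathbb{H}^n$. Consider site or bond percolation on its
Cayley graph. If $G$ is amenable, then $\pc=\pu$. Otherwise
$\pu-\pc\ge\eps(k)>0$. Every Coxeter polyhedron of finite volume in
$\mathbb{H}^n$, $n\ge2$, falls under the second case.
\end{cor}

The proofs are completed in section \ref{secgen} for site percolation, and in
section \ref{secbond} for bond percolation and Coxeter groups. They rest on the
notion of a \emph{connector}: a random walk step $Q$ which percolation can imitate
at a multiplicative cost $\|Q\|^\eta$. Below $\pc$ the exponent $\eta$ cannot be
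negative. Suppose that $\|T_p\|$ has a very large value $L$. We insert a big
cluster after every $O(\log L)$ steps of the walk. These clusters are unlikely to
meet, and each of them multiplies the number of connections by almost $L$. This
lowers $\eta$ by a fixed amount, so $L$ cannot be large on many successive scales.
The difficulty is to count no connection twice, and it is resolved by lemmas
\ref{pivotal} and \ref{near}.

Two ideas are taken from the strategy described in \cite[section 1.2]{OAI}. One is
to consider kernels which select a vertex in a cluster of bounded size, and to
amplify them so as to reduce the ratio between the logarithms of their cost and
of their norm. The other is to use such kernels for leaving a deleted cluster. In
\cite{OAI} the amplification is driven by a hypothetical heavy tail of the
critical cluster size. It is followed by a triangle estimate and a deformation
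argument, and the non-unimodular case is quoted from Hutchcroft's work. Here the
amplification is driven by $\|T_p\|$ itself and yields the theorem directly. No
result of \cite{OAI} or \cite{Hu20} is used. The operator framework is
Hutchcroft's \cite{Hu19}, and the tree and triangle diagrams go back to Aizenman
and Newman \cite{AN}.

For background on percolation, including the Harris and BK inequalities and
Russo's formula, see \cite{Grim,LP}. For Coxeter groups see \cite{Dav}.

\section{Preliminaries}\label{secprelim}

In this section $\Gamma$ is quasi-transitive with degrees at most $d$, where
$d\ge3$. Until section \ref{secbond}, percolation means site percolation.

\begin{denot}
We put $\bar K=K\cup\partial K$. The closed ball of radius $s$ about $v$ is
$B(v,s)$, so that $|B(v,s)|\le d^{s+1}$.

A \emph{kernel} is a matrix $X\colon V\times V\to[0,\infty)$. Its transpose is
$X^*$, and its norm on $\ell^2(V)$ is $\|X\|\in[0,\infty]$. It is \emph{invariant}
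if $X(gx,gy)=X(x,y)$ for all $g\in\mathrm{Aut}(\Gamma)$. A kernel \emph{on}
$O\subseteq V$ is one which vanishes outside $O\times O$. It is \emph{stochastic}
if its rows indexed by $O$ sum to $1$. We write $A$ for the adjacency matrix and
put $J_s(v,w)=\ind\{\dist(v,w)\le s\}$.
\end{denot}

The norm of a kernel increases with its entries and bounds each of them. The norm
of a symmetric kernel is at most the supremum of its row sums. In particular
$\|A\|\le d$ and $\|J_s\|\le d^{s+1}$.

\begin{denot}
A \emph{field} is a function $\rr\colon V\to[0,1]$. Under $\Pr_\rr$ each vertex
$v$ is open independently with probability $\rr(v)$. We write $x\lr y$ if $x$ and
$y$ are joined by a path all of whose vertices, including the ends, are open. We
put $\CC(x)=\{y:x\lr y\}$ and $\tau_\rr(x,y)=\Pr_\rr(x\lr y)$. For a constant field
$p$ we have $T_p=\tau_p$, and we define
\begin{gather*}
T_{p,N}(x,y)=\Pr_p\big(x\lr y,\ |\CC(x)|\le N\big),\qquad U_p=I+AT_p,\\
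\chi_v(p)=\Ex_p|\CC(v)|,\qquad \chi(p)=\max_v\chi_v(p),\qquad
\lambda(p)=1+d\|T_p\|.
\end{gather*}
\end{denot}

The kernels $T_p$ and $T_{p,N}$ are symmetric and invariant, and
$\|U_p\|\le\lambda(p)\le1+d\chi(p)$. By the Harris inequality, for every path
$v_0,\dots,v_n$ and every vertex $z$,
\begin{equation}\label{harris}
\tau_\rr(v_0,z)\ge\rr(v_0)\cdots\rr(v_{n-1})\,\tau_\rr(v_n,z).
\end{equation}

We use the sharpness of the phase transition in the following form.

\begin{thm}[\cite{AV}]\label{sharp}
For site percolation on a quasi-transitive graph, $\chi(p)<\infty$ whenever
$p<\pc$.
\end{thm}

The next two propositions are site versions of known estimates; compare
\cite[lemma 2.4]{Hu19} and \cite{AN}. They are proved in the appendices.

\begin{prop}\label{lip}
With the convention $1/\infty=0$, the function $1/\lambda$ is non-increasing and
$d$-Lipschitz on $[0,1]$, and it vanishes at $1$.
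\end{prop}

\begin{prop}\label{tree}
For all vertices $x,y,y'$,
\begin{equation}\label{three}
\Pr_p\big(y,y'\in\CC(x)\big)\le\sum_wT_p(x,w)U_p(w,y)U_p(w,y').
\end{equation}
For every integer $k\ge1$ there is $C_{k,d}<\infty$, depending only on $k$ and
$d$, such that
\begin{equation}\label{moments}
\Ex_p|\CC(x)|^k\le C_{k,d}\,(1+\chi(p))^{2k-1}.
\end{equation}
\end{prop}

\section{Description of the graph and the connectors}\label{secconn}

\begin{hypot}
In sections \ref{secconn}--\ref{secgen} we fix $d\ge3$, $h>0$ and $\nu$, a graph
$\Gamma\in\GG(d,h,\nu)$, and one orbit $O\subseteq V$ of $\mathrm{Aut}(\Gamma)$. We
put $p_0=1/(2d)$. Unless stated otherwise, constants depend only on $d,h,\nu$. The
restriction of a kernel $X$ to $O\times O$ is denoted by $X^O$.
\end{hypot}

An invariant kernel on $O$ has the same row sum at all points of $O$. Counting
paths gives $\pc\ge1/d$ and $\chi(p_0)\le1/d$. Since also $\|T_p\|\ge p$, we have
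$3/2\le\lambda(p_0)\le2$.

The distance to a given orbit is constant on each orbit, so it takes at most $\nu$
values and is less than $\nu$. Hence \eqref{harris} gives, for $p\ge p_0$,
\begin{equation}\label{types}
\chi_v(p)\ge p_0^\nu\chi(p)\quad(v\in V),\qquad
T_p\le p_0^{-2\nu}J_\nu T_p^OJ_\nu .
\end{equation}

Let $\Delta$ be the combinatorial Laplacian and let $D=I-\Delta/(2d)$. This is a
symmetric invariant stochastic kernel on $V$, supported on pairs at distance at
most $1$. The discrete Cheeger inequality \cite{Dod} states that
$\Delta\ge h^2/(2d)$ as an operator. Also $\Delta\le2d$, so
\begin{equation}\label{cheeger}
\|D\|\le1-\frac{h^2}{4d^2}.
\end{equation}

\begin{df}
Let $q\in[p_0,\pc)$, let $M\ge1$ be an integer, and let $\rho\in(0,1)$ and
$\eta\in\mathbb{R}$. A \emph{$(q,M,\rho,\eta)$-connector} is a symmetric invariant
stochastic kernel $Q$ on $O$ such that:
\begin{itemize}
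\item $\|Q\|\le\rho$, and $Q(x,y)=0$ when $\dist(x,y)>M$;
\item for all $x\in O$, all $z\in V$ and all fields $\rr$ with $\rr\ge q$ on
$B(x,M)$,
\begin{equation}\label{conn}
\tau_\rr(x,z)\ge\rho^\eta\sum_yQ(x,y)\,\tau_\rr(y,z).
\end{equation}
\end{itemize}
We call $\eta$ the \emph{exponent} of the connector.
\end{df}

\begin{lem}\label{nonneg}
The exponent of a connector is non-negative.
\end{lem}

\begin{proof}
Take $\rr\equiv q$ in \eqref{conn} and sum over $z$. This gives
$\chi_x(q)\ge\rho^\eta\chi_x(q)$, and $0<\chi_x(q)<\infty$ by theorem \ref{sharp}.
\end{proof}

\begin{lem}\label{first}
There are constants $M_0$ and $\eta_0>0$ such that $\Gamma$ has a
$(p_0,M_0,\frac12,\eta_0)$-connector.
\end{lem}

\begin{proof}
By \eqref{cheeger} there is a constant $k$ with $d^{2\nu+2}\|D\|^k\le1/2$. The
kernel $(J_\nu D^kJ_\nu)^O$ is symmetric and invariant, and its norm is at most
$1/2$. Its row sum is at least $1$, because every vertex is within distance $\nu$
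of $O$. Divide it by that row sum. The resulting kernel has range at most
$M_0=k+2\nu$. By \eqref{harris} it satisfies \eqref{conn} with the factor
$p_0^{M_0}$, which we write as $2^{-\eta_0}$.
\end{proof}

\section{A basic approach}\label{secbasic}

We first prove two lower bounds for connection probabilities. Combined with the
random walk $D$, the second of them already bounds $\chi$ by a power of $\lambda$.

\subsection{Two gluing inequalities}

The first bound comes from the familiar device of sprinkling on the closed
boundary of a cluster.

\begin{lem}\label{glue}
Let $p<q$, let $N\ge1$ be an integer, and let $\rr$ be a field with $\rr\ge q$ on
$B(x,N)$. Then for every $z$,
$$\tau_\rr(x,z)\ge\frac{q-p}{N}\sum_yT_{p,N}(x,y)\,\tau_\rr(y,z).$$
\end{lem}

\begin{proof}
Give the vertices independent uniform labels $\xi_v\in[0,1]$, and call $v$ open
when $\xi_v\le\rr(v)$. Condition on the event that the cluster of $x$ in
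$\{v:\xi_v\le p\}$ is a given set $K$ with $1\le|K|\le N$. Then
$\bar K\subseteq B(x,N)$. All vertices of $K$ are open, and those of $\partial K$
are open independently with probabilities at least $q-p$. The labels outside
$\bar K$ are unaffected.

Let $y\in K$. We claim that the conditional probability of $x\lr z$ is at least
$(q-p)\tau_\rr(y,z)$. This is clear if $z\in\bar K$. Otherwise consider the event
that an open path outside $\bar K$ joins $z$ to a neighbour of a vertex of
$\partial K$. It depends only on the labels outside $\bar K$. Its probability is
at least $\tau_\rr(y,z)$, since it contains the event $y\lr z$. When it occurs, it
is enough that one such vertex of $\partial K$ be open. This proves the claim.

Now average the claim over $y\in K$, use $|K|\le N$, and sum over $K$.
\end{proof}

The second bound needs no increase of the parameter. Instead, the part of the
connection lying beyond the first cluster is thinned.

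\begin{lem}\label{pivotal}
Let $\rr$ and $\Psi$ be fields and let $x,z\in V$. For a finite connected set
$K\ni x$ put
$$\rr_K=\rr\,(1-\Psi)\,\ind_{V\setminus\bar K},\qquad
g_K(w,z)=\Pr_{\rr_K}(v\lr z\text{ for some neighbour }v\text{ of }w).$$
\begin{enumerate}
\item[(a)] We have
$$\tau_\rr(x,z)\ge\sum_K\Pr_\rr(\CC(x)=K)\sum_{w\in\partial K}
\Psi(w)\,\rr(w)\,g_K(w,z).$$
\item[(b)] If $\dist(v,K)\le s+1$ and $\rr(1-\Psi)\ge p_0$ on $B(v,s)$, then
$$\tau_{\rr_K}(v,z)\le p_0^{-s}\sum_{w\in\partial K\cap B(v,s)}\rr(w)\,g_K(w,z).$$
\end{enumerate}
\end{lem}

\begin{proof}
(a) Mark each vertex $v$ with probability $\Psi(v)$, independently of everything
else. For $w\in\partial K$ let $\mathcal E(K,w)$ be the following event:
\begin{itemize}
\item all of $K$ is open and all of $\partial K\setminus\{w\}$ is closed;
\item $w$ is open and marked;
\item a path of open unmarked vertices outside $\bar K$ joins a neighbour of $w$
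to $z$.
\end{itemize}
The three conditions concern disjoint sets of vertices. So $\mathcal E(K,w)$ has
probability at least $\Pr_\rr(\CC(x)=K)\Psi(w)\rr(w)g_K(w,z)$. On this event
$x\lr z$, and every open path from $x$ to $z$ passes through $w$.

It remains to show that these events are pairwise disjoint. Suppose that
$\mathcal E(K,w)$ and $\mathcal E(K',w')$ both occur and that $w\ne w'$. A simple
open path from $x$ to $z$ visits both vertices, say $w$ first. Follow it up to
$w$, and continue along the unmarked path given by $\mathcal E(K,w)$. We obtain an
open path from $x$ to $z$ which avoids the marked vertex $w'$, and this is
impossible. Hence $w=w'$. Then $K=K'$, since both sets are the cluster of $x$ once
$w$ is closed.

(b) The left-hand side vanishes if $v\in\bar K$. Otherwise let $v=v_0,\dots,v_n$
be a shortest path from $v$ to $K$, so that $2\le n\le s+1$. The vertex
$w=v_{n-1}$ lies in $\partial K\cap B(v,s)$, and $\rr(w)\ge p_0$. The vertices
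$v_0,\dots,v_{n-2}$ lie in $B(v,s)\setminus\bar K$. By \eqref{harris},
$g_K(w,z)\ge\tau_{\rr_K}(v_{n-2},z)\ge p_0^{n-2}\tau_{\rr_K}(v,z)$, which gives
(b).
\end{proof}

\subsection{Growth of the expected cluster size}

The next proof is a variant of the triangle argument of \cite{AN}.

\begin{prop}\label{chi}
There is a constant $C$ such that, for $p_0\le p<p'<\pc$,
$$\chi(p)\le\frac{\lambda(p')^C}{p'-p}.$$
\end{prop}

\begin{proof}
Apply lemma \ref{pivotal} with any vertex $x$, with $\rr\equiv p'$ and with
$\Psi\equiv1-p/p'$. Then $\Psi\ge p'-p$ and $\rr_K=p\ind_{V\setminus\bar K}$. Put
$\phi_K(v)=\sum_z\tau_{\rr_K}(v,z)$. Let $K$ be the cluster of $x$ under
$\Pr_{p'}$, which is a.s.\ finite. For an integer $k\ge1$ we estimate
$$\Sigma=\Ex\sum_{y\in K}\sum_vD^k(y,v)\,\phi_K(v)$$
from both sides.

The columns of $D^k$ sum to $1$, and only vertices $v$ with $\dist(v,K)\le k$
contribute. Part (b) of lemma \ref{pivotal} with $s=k$, followed by part (a),
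gives
\begin{equation}\label{upper}
\Sigma\le p_0^{-k}d^{k+1}\,\Ex\sum_{w\in\partial K}\sum_zp'g_K(w,z)
\le p_0^{-k}d^{k+1}\,\frac{\chi_x(p')}{p'-p}.
\end{equation}

For the lower bound, fix $K$ and consider percolation with parameter $p$. If
$v\lr z$ but no open path from $v$ to $z$ avoids $\bar K$, then a simple open path
from $v$ to $z$ visits some $a\in\bar K$. By the BK inequality this has
probability at most $\sum_{a\in\bar K}T_p(v,a)U_p(a,z)$. Since $\chi(p)\ge p_0$, we
have $\sum_zU_p(a,z)\le1+d\chi(p)\le3d\chi(p)$. With \eqref{types} this gives
$$\phi_K(v)\ge\chi(p)\Big(p_0^\nu-3d\sum_{a\in\bar K}T_p(v,a)\Big).$$
Next, $\ind_{\bar K}\le J_1\ind_K$, so \eqref{three} yields
$$\Ex\sum_{y\in K}\sum_{a\in\bar K}(D^kT_p)(y,a)
\le\sum_wT_{p'}(x,w)\,\big(U_{p'}D^kT_pJ_1U_{p'}^*\big)(w,w)
\le d\,\chi_x(p')\,\lambda(p')^3\|D\|^k .$$
Therefore
\begin{equation}\label{lower}
\Sigma\ge\chi_x(p')\,\chi(p)\big(p_0^\nu-3d^2\lambda(p')^3\|D\|^k\big).
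\end{equation}
By \eqref{cheeger} and $\lambda(p')\ge3/2$, the bracket is at least $p_0^\nu/2$
for some $k$ which is at most a constant times $\log\lambda(p')$. Compare
\eqref{upper} with \eqref{lower} and cancel $\chi_x(p')\in(0,\infty)$. We get
$\chi(p)\le2p_0^{-\nu-k}d^{k+1}/(p'-p)$, which is the assertion.
\end{proof}

\begin{cor}\label{poly}
There is an integer constant $b\ge1$ with the following property. Let $p\ge p_0$
satisfy $2\lambda(p)<\lambda(\pc)$, and put $p'=p+1/(2d\lambda(p))$. Then
$$p'<\pc,\qquad\lambda(p')\le2\lambda(p),\qquad\chi(p)\le\lambda(p)^b .$$
\end{cor}

\begin{proof}
Proposition \ref{lip} gives $p'<1$ and $\lambda(p')\le2\lambda(p)<\lambda(\pc)$.
Hence $p'<\pc$. Now apply proposition \ref{chi} and recall that
$\lambda(p)\ge3/2$.
\end{proof}

\section{The general case}\label{secgen}

The main step lowers the exponent of a connector by an amount which does not
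depend on the connector. From now on $b$ is the constant from corollary
\ref{poly}.

\begin{prop}\label{improve}
Let $M\ge1$, $\rho\in(0,1)$, $\eta\ge0$ and $\Lambda\ge2$. There are $M'$,
$\rho'\in(0,1)$ and $\Lambda'>\Lambda$, depending only on $M,\rho,\eta,\Lambda$ and
on $d,h,\nu$, with the following property. Suppose that $\Gamma$ has a
$(q,M,\rho,\eta)$-connector with $\lambda(q)\le\Lambda$, and that
$\lambda(\pc)>\Lambda'$. Then $\Gamma$ has a
$\big(q',M',\rho',\eta-\frac1{24b}\big)$-connector with $\lambda(q')\le\Lambda'$.
\end{prop}

The proof occupies subsections \ref{subnear}--\ref{subnew}. In it, the positive
constants $c,C$ and the meaning of ``$L$ is large'' may depend on
$M,\rho,\eta,\Lambda,d,h,\nu$, but on nothing else.

\begin{denot}
Let $Q$ be the given connector, and let $L\ge2\Lambda$ be a large integer. Put
$$\Lambda'=2L,\qquad N=L^{3b},\qquad j=12b+8,\qquad\delta=\frac1{2d\Lambda}.$$
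Let $m$ be the least integer with $\rho^m\le N^{-2}$. Thus $1\le m\le C\log L$ and
$\rho^m>\rho N^{-2}$. By proposition \ref{lip} there is $p\in(q,\pc)$ with
$\lambda(p)=L$, and $p-q\ge\delta$. Put $q'=p+1/(2dL)$.
\end{denot}

Corollary \ref{poly} gives $q'<\pc$, $\lambda(q')\le\Lambda'$ and
$\chi(p)\le L^b$. By \eqref{moments}, for every integer $k\ge1$ and every $x$,
\begin{equation}\label{tail}
\sum_y(T_p-T_{p,N})(x,y)\le N^{-k}\,\Ex_p|\CC(x)|^{k+1}\le C_kL^{1-k},
\end{equation}
where $C_k$ depends only on $k$ and $d$. In particular $\|T_p-T_{p,N}\|\le C/L$.
By \eqref{types} we have $\|T_p^O\|\ge cL$. So, for large $L$,
\begin{equation}\label{big}
\|T_{p,N}^O\|\ge cL .
\end{equation}

\subsection{Near pairs}\label{subnear}

The next lemma turns a large norm into a large row sum. This row sum is carried
by pairs which every invariant kernel of small norm almost misses.

\begin{lem}\label{near}
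Let $X$ be a symmetric invariant kernel on $O$ of finite norm. There is a
symmetric invariant kernel $\psi\le1$ on $O$ such that, for every $x\in O$ and
every invariant kernel $Y$ on $O$,
\begin{equation}\label{psi}
\sum_yX(x,y)\psi(x,y)\ge\tfrac12\|X\|,\qquad
\sum_yY(x,y)\psi(x,y)\le2\|Y\| .
\end{equation}
\end{lem}

\begin{proof}
Choose a unit vector $f\ge0$ in $\ell^2(O)$ with
$\langle f,Xf\rangle\ge\|X\|/2$. Let $\omega$ range over the orbits of
$\mathrm{Aut}(\Gamma)$ on unordered pairs $\{x,y\}\subseteq O$, where $x=y$ is
allowed. The indicator of $\omega$ is a symmetric invariant kernel $I_\omega$ on
$O$. Its row sum $n_\omega$ is finite and positive, and
$\|I_\omega\|\le n_\omega$. Define
$$\psi(x,y)=\frac{\langle f,I_\omega f\rangle}{n_\omega}\in[0,1]
\qquad\text{for }\{x,y\}\in\omega .$$
Then $\sum_yI_\omega(x,y)\psi(x,y)=\langle f,I_\omega f\rangle$. Every symmetric
invariant kernel $Y$ on $O$ is a non-negative combination of the $I_\omega$, so it
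satisfies $\sum_yY(x,y)\psi(x,y)=\langle f,Yf\rangle$. Taking $Y=X$ gives the
first inequality. For the second, bound a general $Y$ by $Y+Y^*$.
\end{proof}

\subsection{One link}

Let $\psi$ be given by lemma \ref{near} for $X=T_{p,N}^O$. By \eqref{big},
$$Z:=\sum_yT_{p,N}(x,y)\psi(x,y)\ge cL\qquad(x\in O).$$

\begin{df}
A \emph{link from} $x\in O$ is a random sequence $(K,v_0,\dots,v_m)$, sampled as
follows. The pair $(K,v_0)$, where $|K|\le N$ and $v_0\in K\cap O$, is chosen with
probability
$$Z^{-1}\,\Pr_p(\CC(x)=K)\,\psi(x,v_0).$$
Given this pair, $v_0,\dots,v_m$ is the Markov chain with transition kernel $Q$.
We call $K$ the \emph{cluster} of the link, $v_0,\dots,v_m$ its \emph{walk}, and
$v_m$ its \emph{end}.
\end{df}

The law of $v_0$ is $R(x,\cdot)$, where $R(x,y)=Z^{-1}T_{p,N}(x,y)\psi(x,y)$. This
kernel is symmetric and stochastic on $O$, so $\|R\|\le1$. The end has law
$H(x,\cdot)$, where $H=RQ^m$. Let $S(x,w)$ be the probability that $w\in K$, with
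$S(x,\cdot)=0$ for $x\notin O$. Since $|K|\le N$ and $\psi\le1$, we have
$S\le NT_p/Z$. All these kernels are invariant, and
\begin{equation}\label{HS}
\|H\|\le N^{-2},\qquad\|S\|\le CN .
\end{equation}

For $x\in O$ we define a marking field and a constant by
$$\Psi_x(w)=\theta\sum_{t=1}^m(\psi Q^tJ_{2M})(x,w),\qquad
\theta=\frac{\delta}{j\,m\,d^{2M+1}},\qquad
\kappa=Z\,\theta\,p_0^{2M}\rho^{\eta m}.$$
The columns of $Q^t$ sum to at most $1$, so all entries of $\psi Q^t$ are at most
$1$. Hence $\Psi_x\le\delta/j$. For large $L$ we also have
\begin{equation}\label{kappa}
\kappa\ge\frac{cL}{\log L}\,N^{-2\eta}\ge L^{1/2}N^{-2\eta}.
\end{equation}

\begin{lem}\label{link}
Let $x\in O$ and $F\subseteq V$. Let $\rr\le p$ be a field with
$\rr\ge q+\delta/j$ outside $F$. Let $(K,v_0,\dots,v_m)$ be a link from $x$, and
put
$$\rr_K=\rr\,(1-\Psi_x)\,\ind_{V\setminus\bar K},\qquad
W=\ind\{\dist(v_t,F)>2M\text{ for }0\le t\le m\}\prod_{w\in K}\frac{\rr(w)}p .$$
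Then for every $z$,
$$\tau_\rr(x,z)\ge\kappa\,\Ex\big[W\,\tau_{\rr_K}(v_m,z)\big].$$
\end{lem}

\begin{proof}
Fix $K$ and $z$, and write $\phi=\tau_{\rr_K}(\cdot,z)$. Note that
$\rr(1-\Psi_x)\ge q$ outside $F$. Define
\begin{align*}
O_1&=\{v\in O:\dist(v,F)>2M,\ \dist(v,K)>M+1\},\\
O_2&=\{v\in O:\dist(v,F)>2M,\ \dist(v,K)\le2M+1\}.
\end{align*}
If $v\in O_1$, then $\rr_K\ge q$ on $B(v,M)$, so \eqref{conn} gives
\begin{equation}\label{super}
(Q\phi)(v)\le\rho^{-\eta}\phi(v)\qquad(v\in O_1).
\end{equation}

Run the $Q$-chain from $v_0=y\in K\cap O$. Let $\mathcal A$ be the event that
$\dist(v_t,F)>2M$ for $0\le t\le m$. Let $t-1$ be the last time before $m$ at
which the chain is within distance $M+1$ of $K$. It exists because $v_0\in K$. On
$\mathcal A$ we have $v_t\in O_2$, and $v_s\in O_1$ for $t\le s<m$. Sum over the
values of $t$ and $v_t$, and apply the Markov property together with
\eqref{super}, $m-t$ times. Since $\eta\ge0$, we obtain
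$$\Ex_y[\ind_{\mathcal A}\,\phi(v_m)]
\le\rho^{-\eta m}\sum_{t=1}^m\sum_{v\in O_2}Q^t(y,v)\,\phi(v).$$
For $v\in O_2$, lemma \ref{pivotal}(b) applies with $\Psi=\Psi_x$ and $s=2M$.
Multiply the last inequality by $\psi(x,y)$, sum over $y$, and recall the
definition of $\Psi_x$. This gives
\begin{align*}
\sum_{y\in K\cap O}\psi(x,y)\,\Ex_y[\ind_{\mathcal A}\,\phi(v_m)]
&\le\rho^{-\eta m}\sum_{t=1}^m\sum_{v\in O_2}(\psi Q^t)(x,v)\,\phi(v)\\
&\le\rho^{-\eta m}p_0^{-2M}\theta^{-1}
\sum_{w\in\partial K}\Psi_x(w)\,\rr(w)\,g_K(w,z).
\end{align*}
Because $\rr\le p$ on $\partial K$, we have
$$\Pr_p(\CC(x)=K)\prod_{w\in K}\frac{\rr(w)}p\le\Pr_\rr(\CC(x)=K).$$
Multiply the last two inequalities and sum over $K\ni x$ with $|K|\le N$. The
left-hand side becomes $Z\,\Ex[W\tau_{\rr_K}(v_m,z)]$. By lemma \ref{pivotal}(a),
the right-hand side is at most
$\rho^{-\eta m}p_0^{-2M}\theta^{-1}\tau_\rr(x,z)$.
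\end{proof}

\subsection{A chain of links}

\begin{lem}\label{chain}
If $L$ is large, then for every $x\in O$ there is a function $\mu_x\ge0$ on $O$
such that
$$\sum_z\mu_x(z)\ge\tfrac12,\qquad\mu_x\le H^j(x,\cdot),\qquad
p_0\kappa^j\mu_x\le T_p(x,\cdot).$$
\end{lem}

\begin{proof}
Put $x_0=x$. For $i=0,\dots,j$ in turn, sample a fresh link from $x_i$. Denote its
cluster by $K_i$, the first vertex of its walk by $y_i$, and its end by $x_{i+1}$.
Define
$$F_i=\bigcup_{l<i}\bar K_l,\qquad
\rr_i=p\,\ind_{V\setminus F_i}\prod_{l<i}(1-\Psi_{x_l}).$$
Outside $F_i$ we have $\rr_i\ge p-i\delta/j\ge q+(j-i)\delta/j$. So for $i<j$,
lemma \ref{link} applies to link $i$ with $F=F_i$ and $\rr=\rr_i$, and the field
$\rr_K$ in that lemma is $\rr_{i+1}$. Let $W_i$ be the corresponding weight.
Applying the lemma $j$ times gives
$$T_p(x,z)\ge\kappa^j\,\Ex\big[W_0\cdots W_{j-1}\,\tau_{\rr_j}(x_j,z)\big].$$
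If $x_j\notin F_j$, then $\tau_{\rr_j}(x_j,x_j)=\rr_j(x_j)\ge p_0$. Put
$$W=W_0\cdots W_{j-1}\,\ind\{x_j\notin F_j\},\qquad
\mu_x(z)=\Ex\big[W\,\ind\{x_j=z\}\big].$$
Since $W\le1$ and $x_j$ has law $H^j(x,\cdot)$, the second and third assertions
hold. It remains to show that $\Ex W\ge1/2$.

We have $x_j\in K_j$, and $1-\prod a_i\le\sum(1-a_i)$ for $a_i\in[0,1]$. Hence
\begin{equation}\label{errors}
1-W\le\sum_{0\le l<i\le j}\Big(\ind\{K_i\cap\bar K_l\ne\emptyset\}
+\ind_{\mathcal B(l,i)}+\sum_{w\in K_i}\Psi_{x_l}(w)\Big),
\end{equation}
where $\mathcal B(l,i)$ is the event that the walk of link $i$ comes within
distance $2M$ of $\bar K_l$.

Fix $l<i$. Given $(K_l,y_l)$, the vertex $x_i$ has law $Y(y_l,\cdot)$, where
$Y=Q^mH^{i-l-1}$ and $\|Y\|\le N^{-2}$. By \eqref{HS} and the Cauchy--Schwarz
inequality,
$$\Pr(K_i\cap\bar K_l\ne\emptyset)\le\Ex\sum_{w\in\bar K_l}(YS)(y_l,w)
\le\|YS\|\sqrt{(d+1)N}\le CN^{-1/2}.$$
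Under the same conditioning, the vertex number $t$ of the walk of link $i$ has law
$(YRQ^t)(y_l,\cdot)$. All entries of this kernel are at most $N^{-2}$. At most
$d^{2M+2}N$ vertices lie within distance $2M$ of $\bar K_l$, so
$$\Pr(\mathcal B(l,i))\le(m+1)\,d^{2M+2}N^{-1}.$$

For the last term in \eqref{errors} we condition on $x_l$ only. The probability
that $w\in K_i$ is then $(H^{i-l}S)(x_l,w)$. Since $Q$ and $J_{2M}$ are symmetric,
$$\Ex\Big[\sum_{w\in K_i}\Psi_{x_l}(w)\,\Big|\,x_l\Big]
=\theta\sum_{t=1}^m\sum_y\big(H^{i-l}SJ_{2M}Q^t\big)(x_l,y)\,\psi(x_l,y).$$
Each $H^{i-l}SJ_{2M}Q^t$ is an invariant kernel on $O$. By \eqref{psi} and
\eqref{HS}, the right-hand side is at most
$2\theta m\,d^{2M+1}\|H\|\,\|S\|\le CN^{-1}$.

The number of pairs $(l,i)$ is a constant and $m\le C\log L$. So the expectation
of \eqref{errors} is at most $1/2$ for large $L$.
\end{proof}

\subsection{The new connector}\label{subnew}

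\begin{proof}[Proof of proposition \ref{improve}]
Put $u=p_0L^{j/2}N^{-2\eta j}$. By \eqref{kappa} and lemma \ref{chain}, we have
$T_p(x,\cdot)\ge u\mu_x$ for $x\in O$. The number $u$ is a constant times a fixed
power of $L$. So \eqref{tail}, with a suitable fixed $k$, shows that the row sums
of $T_p-T_{p,N}$ are at most $u/4$ for large $L$.

Consider the entrywise minimum
$$X=\min\big(u^{-1}T_{p,N},\ H^j+(H^j)^*\big).$$
It is a symmetric invariant kernel on $O$, of range at most $N$, and
$\|X\|\le2N^{-2j}$. For $x\in O$ we have
$$X(x,\cdot)\ge\mu_x-u^{-1}(T_p-T_{p,N})(x,\cdot),$$
so the row sum of $X$ is at least $1/4$. Let $Q'$ be $X$ divided by its row sum.
Then $Q'$ is a symmetric invariant stochastic kernel on $O$, and
$$\|Q'\|\le\rho':=8N^{-2j}<1,\qquad T_{p,N}\ge\tfrac14uQ'.$$

Put $M'=N$. If $x\in O$ and $\rr\ge q'$ on $B(x,N)$, then lemma \ref{glue} gives
$$\tau_\rr(x,z)\ge\frac{u}{8dLN}\sum_yQ'(x,y)\,\tau_\rr(y,z).$$
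Let $\eta'=\eta-1/(24b)$. Our choices of $j$ and $N$ give $j/2-1-3b=j/4+1$ and
$L^{j/4}=N^{2j/(24b)}$. Therefore, for large $L$,
$$\frac u{8dLN}=\frac{p_0}{8d}\,L\,\big(N^{-2j}\big)^{\eta'}
\ge8^\eta\big(N^{-2j}\big)^{\eta'}\ge(\rho')^{\eta'}.$$
Thus $Q'$ is a $(q',M',\rho',\eta')$-connector, and we have seen that
$\lambda(q')\le\Lambda'$. Every requirement on $L$ involved only
$M,\rho,\eta,\Lambda,d,h,\nu$. Hence $M'$, $\rho'$ and $\Lambda'$ depend only on
these numbers.
\end{proof}

\subsection{The proof}

\begin{thm*}[theorems \ref{main} and \ref{norm} recalled, for site percolation]
There are constants $\eps>0$ and $C<\infty$ such that $\pc+\eps<1$,
$\|T_{\pc+\eps}\|\le C$, $\pu\ge\pc+\eps$, and $\chi(p)\le C/(\pc-p)$ for $p<\pc$.
\end{thm*}

\begin{proof}
Take $M_0$ and $\eta_0$ from lemma \ref{first}, and put $\rho_0=1/2$,
$\Lambda_0=2$ and $\eta_i=\eta_0-i/(24b)$. Let $n$ be the least integer with
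$\eta_n<0$. For $i<n$, let $(M_{i+1},\rho_{i+1},\Lambda_{i+1})$ be the numbers
which proposition \ref{improve} assigns to $(M_i,\rho_i,\eta_i,\Lambda_i)$. They
all depend only on $d,h,\nu$, and the $\Lambda_i$ increase.

Suppose that $\lambda(\pc)>\Lambda_n$. We have $\lambda(p_0)\le\Lambda_0$, so we
may start from the connector of lemma \ref{first} and apply proposition
\ref{improve} $n$ times. The result is a connector with exponent $\eta_n<0$,
contrary to lemma \ref{nonneg}. Therefore
$$\lambda(\pc)\le\Lambda_n .$$
Put $\eps=1/(2d\Lambda_n)$. Proposition \ref{lip} gives $\pc+\eps<1$ and
$\lambda(\pc+\eps)\le2\Lambda_n$, which bounds $\|T_{\pc+\eps}\|$. The bound on
$\chi(p)$ for $p\ge p_0$ follows from proposition \ref{chi} by letting $p'$
increase to $\pc$. For $p<p_0$ we have $\chi(p)\le1$.

Finally, suppose that at some parameter $p$ there is a.s.\ exactly one infinite
cluster. By quasi-transitivity, $\alpha=\min_v\Pr_p(|\CC(v)|=\infty)$ is positive.
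The Harris inequality gives $T_p(x,y)\ge\alpha^2$ for all $x,y$, so
$\|T_p\|=\infty$. Hence $p>\pc+\eps$, and so $\pu\ge\pc+\eps$.
\end{proof}

\section{The case of bonds and of reflection groups}\label{secbond}

\begin{proof}[Proof of theorems \ref{main} and \ref{norm} for bond percolation]
Let $\Gamma\in\GG(d,h,\nu)$, and let $\Gamma'$ be its line graph. The degrees of
$\Gamma'$ are at most $2d$, and it has at most $d\nu$ vertex orbits. Let $E$ be a
finite set of edges of $\Gamma$ and let $K$ be the set of their endpoints, so that
$|K|\ge2|E|/d$. Every edge from $K$ to $\partial K$ belongs to the boundary of $E$
in $\Gamma'$, and there are at least $h|K|$ such edges. Thus
$\Gamma'\in\GG(2d,2h/d,d\nu)$.

Bond percolation on $\Gamma$ is site percolation on $\Gamma'$, and the infinite
clusters correspond bijectively. So the two models have the same $\pc$ and the
same $\pu$. Let $T_p'$ be the site kernel of $\Gamma'$, and let $X$ be the
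vertex--edge incidence matrix of $\Gamma$. The bond kernel of $\Gamma$ satisfies
$T_p\le I+XT_p'X^*$. The row sums of $X$ are at most $d$ and its column sums are
$2$, so $\|X\|^2\le2d$. The bounds on the norm and on the row sums therefore pass
from $T_p'$ to $T_p$.
\end{proof}

\begin{proof}[Proof of corollary \ref{coxeter}]
The amenable case follows from \cite{BK,GKN}. The reflection group of a Coxeter
polyhedron of finite volume is a lattice in $\mathrm{Isom}(\mathbb{H}^n)$, so it
is non-amenable.

Let $G$ be non-amenable. Its Cayley graph $\Gamma$ is transitive of degree $k$,
and theorem \ref{main} gives $\pc<\pu$. To get a gap which depends only on $k$, we
need a lower bound for $h(\Gamma)$ in terms of $k$.

The group $G$ embeds in $\mathrm{GL}_k(\mathbb{R})$ \cite[section 6.12]{Dav}.
Breuillard's uniform Tits alternative \cite{Br} provides $s=s(k)$ with this
property: if a finite symmetric subset of $\mathrm{GL}_k(\mathbb{R})$ generates a
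group which is not virtually solvable, then two words of length at most $s$ in it
freely generate a free group. The cosets of this free group partition $G$ into
$4$-regular trees. In these trees a finite set $K$ has at least $2|K|$ outer
neighbours. Each of them is within distance $s-1$ of $\partial K$ in $\Gamma$.
Hence $h(\Gamma)\ge2k^{-s}$.
\end{proof}

\section{Remarks on using particular tools}\label{secrems}

Non-amenability enters only through \eqref{cheeger}. Symmetry of the graph is used
in theorem \ref{sharp}, in \eqref{types}, in lemma \ref{near}, and to make row
sums constant. The mass-transport principle is never needed, because the kernels
whose column sums matter are symmetric. This is why unimodularity plays no role.

The constants are very poor: in each application of proposition \ref{improve}, $L$
has to be exponentially large in the previous range $M$. We do not know the true
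order of $\eps(d,h,\nu)$. Nor do we know whether, for transitive graphs, the ratio
$\pu/\pc$ can be bounded away from $1$ in terms of the spectral radius alone.

The dependence on $d$ in theorem \ref{main} is necessary. Take a non-amenable
transitive graph with $\pu<1$ for site percolation \cite{BS01}. Replace each
vertex by a clique of size $n$ and each edge by a complete bipartite graph. The
new graph is transitive, and its isoperimetric constant is no smaller. Site
percolation on it with parameter $p$ projects to site percolation on the old graph
with parameter $1-(1-p)^n$. So its $\pu$ tends to $0$ as $n\to\infty$.

The dependence on $\nu$ is necessary as well.

\begin{prop}
There are quasi-transitive graphs $\Gamma_n$ with degrees at most $7$ and with
$\inf_nh(\Gamma_n)>0$, such that $\pu(\Gamma_n)-\pc(\Gamma_n)\to0$ for site
percolation.
\end{prop}

\begin{proof}
Let $p_*\in(0,1)$ be the critical probability of site percolation on $\ZZ^2$, and
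choose $s$ with $p_*<2^{-1/s}$. Let $\mathbb T$ be the $3$-regular tree with every
edge replaced by a path of $s$ edges. Its expected cluster size is finite for
$p<2^{-1/s}$. The group $\ZZ_2*\ZZ_2*\ZZ_2$ acts simply transitively on the branch
points of $\mathbb T$ and is residually finite. So some subgroup of finite index
has an orbit $V_n$ of branch points whose mutual distances are at least $n$.

The graph $\Gamma_n$ has vertex set $V(\mathbb T)\times\ZZ^2$. Its edges are those
of all the trees $\mathbb T\times\{a\}$, and those of the \emph{layers}
$\{v\}\times\ZZ^2$ with $v\in V_n$. It is quasi-transitive, and
$h(\Gamma_n)\ge h(\mathbb T)>0$. For $p<2^{-1/s}$ all clusters within the trees
are a.s.\ finite, so every infinite cluster contains infinitely many layer
vertices.

Let $p<p_*$, and let $\beta<\infty$ be the expected cluster size in $\ZZ^2$. A
simple path between layer vertices alternates between paths in layers and tree
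geodesics joining distinct layers. By the BK inequality, the expected number of
layer vertices connected to a given one is at most
$$\sum_{k\ge0}\beta^{k+1}\gamma_n^k,\qquad\text{where}\quad
\gamma_n=\sum_{v\in V_n\setminus\{v_0\}}p^{\dist(v_0,v)-1}\quad(v_0\in V_n).$$
Since $\gamma_n\to0$, this is finite for large $n$. Hence
$\liminf_n\pc(\Gamma_n)\ge p_*$.

Now let $p_*<p<2^{-1/s}$. If $F$ is a finite subtree of $\mathbb T$ which meets
$V_n$, then the subgraph induced on $F\times\ZZ^2$ is connected, amenable and
quasi-transitive. So it has exactly one infinite cluster. It follows that the
infinite clusters of all the layers lie in a single cluster $\CC$ of $\Gamma_n$.
It also follows that an infinite cluster meeting only finitely many layers equals
$\CC$: take for $F$ the convex hull of these layers.

Finally, explore the cluster of a given vertex, and reveal a whole layer when the
exploration first reaches it. Each time, the vertex reached lies in the infinite
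cluster of the new layer with the same positive conditional probability. So a
cluster meeting infinitely many layers a.s.\ equals $\CC$ too. Thus
$\pu(\Gamma_n)\le p_*$.
\end{proof}

\appendix

\section{Estimate for the variation of the norm}

\begin{proof}[Proof of proposition \ref{lip}]
Let $F\subseteq V$ be finite. Let $T$, $U$ and $\lambda_F$ be $T_p$, $U_p$ and
$\lambda$ for the subgraph induced on $F$. The entries of $T$ are non-decreasing
polynomials in $p$.

Suppose that $w$ is pivotal for $x\lr z$. Once $w$ is opened, it lies on a simple
open path from $x$ to $z$. The parts of this path strictly before and strictly
after $w$ are disjoint. By the BK inequality, $w$ is pivotal with probability at
most $U(w,x)U(w,z)$. Russo's formula then gives
$0\le\mathrm dT/\mathrm dp\le U^*U$ entrywise.

Since $\|U\|\le\lambda_F$, the Lipschitz function $\lambda_F$ satisfies
$0\le\lambda_F'\le d\lambda_F^2$ almost everywhere. So $1/\lambda_F$ is
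non-increasing and $d$-Lipschitz. As $F$ increases to $V$, the matrix $T$
increases entrywise to $T_p$, and hence $\lambda_F$ increases to $\lambda$. Both
properties pass to the limit. Finally, all entries of $T_1$ equal $1$, so
$\lambda(1)=\infty$.
\end{proof}

\section{Estimate for the moments of the cluster size}

\begin{proof}[Proof of proposition \ref{tree}]
Suppose that $y_1,\dots,y_k\in\CC(x)$. Take a finite open tree rooted at $x$ which
contains these vertices. Let $w$ be the last common vertex of the paths from $x$
to the $y_i$ in this tree, and put $I_0=\{i:y_i=w\}$. Split the remaining indices
into non-empty blocks $I_1,\dots,I_s$, according to the child $w_t$ of $w$ through
which the path continues. By the choice of $w$, either $I_0\ne\emptyset$ or
$s\ge2$. The events
$$\{x\lr w\}\qquad\text{and}\qquad
\{w_t\lr y_i\text{ for all }i\in I_t\},\quad t=1,\dots,s,$$
occur on pairwise disjoint sets of vertices. For $k=2$, the BK inequality and a
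union bound now give \eqref{three}.

For general $k$, put $m_k=\max_x\Ex_p|\CC(x)|^k$. The same argument, summed over
the $y_i$, the $w_t$ and $w$, gives
$$m_k\le\chi(p)\sum_{(I_0,\dots,I_s)}\ \prod_{t=1}^s\big(d\,m_{|I_t|}\big).$$
The number of terms depends only on $k$, and $|I_t|<k$ for $t\ge1$. By induction
on $k$, each term contributes at most a constant times $1+\chi(p)$ raised to the
power
$$1+\sum_{t=1}^s(2|I_t|-1)=1+2(k-|I_0|)-s\le2k-1 .$$
This proves \eqref{moments}.
\end{proof}

\end{document}
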